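\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sI}{\mathcal I}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\wt}{\widetilde}
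\newcommand{\ov}{\overline}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[An effective Merkurjev--Suslin theorem]
{Equivariant Chern Numbers and an Effective Merkurjev--Suslin Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary field containing a primitive $p$-th root of unity, we show that a central simple algebra of exponent $p$ and index $n$ is Brauer equivalent to a tensor product of at most $p^{6n^2p^n}$ symbol algebras of degree $p$. We deduce explicit bounds for all prime power exponents. For general index, such bounds were known only under additional hypotheses on the field.

The proof does not use the Merkurjev--Suslin theorem. The symbols come from the solutions of a system of polynomial equations of bounded size which is invariant under a finite Heisenberg group. We use Morava $K$-theory and modular invariant theory to show that the number of orbits of solutions is prime to $p$.
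\end{abstract}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:Intro}
Let $F$ be a field which contains a primitive $m$-th root of unity $\zeta$. For $a,b\in F^\times$, the symbol algebra $(a,b)_m$ is generated by two elements $x,y$ with $x^m=a$, $y^m=b$ and $yx=\zeta xy$. Merkurjev and Suslin \cite{MS} proved that every central simple $F$-algebra $A$ of exponent dividing $m$ is Brauer equivalent to a tensor product of such algebras. The least possible number of factors is the \emph{symbol length} of $A$.

Applying this theorem to a generic algebra shows that the symbol length is bounded in terms of $m$ and the index of $A$. This argument gives no value for the bound, and finding one is a well known problem (see \cite[\S~3]{ABGV}).

Over general fields, the answer is known in a few cases. In exponent $2$, two symbols suffice for index $4$ by Albert \cite{Albert}, and four suffice for index $8$ by Tignol \cite{Tignol}. In prime index $p$, one has the bound $(p-1)!$ of Rosset and Tate \cite{RT}. One symbol is enough for $p=3$ by Wedderburn, and for $p=5$ by the recent work of Belmans and Van den Bergh \cite{BV}. Matzri \cite{Matzri-1} gave bounds for index $9$.

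The known results for arbitrary index depend on the field. Florence \cite{Florence} solved the corresponding problem for $p$-algebras in characteristic $p$. Matzri \cite{Matzri-2} solved the problem for fields which contain a $C_i$-field, for instance a finite or an algebraically closed field. He starts from a presentation given by \cite{MS} and shortens it using the Tsen--Lang theorem. This does not apply to the generic algebras over $\Q(\zeta)$. To our knowledge, the literature contains no explicit bound valid for all fields of characteristic zero, even for exponent $2$ and index $16$. This paper gives such a bound for every index and every prime power exponent. The case of general exponent follows by primary decomposition.

\subsection{The main results}
Let $p$ be a prime. For a power $n>1$ of $p$, we set
\[
b(n)=p^{\,6n^2p^n}.
\]

\begin{thm}\label{thm:Main}
Let $F$ be a field containing a primitive $p$-th root of unity. Then every central simple $F$-algebra of exponent dividing $p$ and index dividing $n$ is Brauer equivalent to a tensor product of at most $b(n)$ symbol algebras of degree $p$.
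\end{thm}

We obtain this by corestriction from the next result. What is needed for this purpose is the bound on $[L:F]$, since a presentation over an extension of unknown degree gives no bound over $F$.

\begin{thm}\label{thm:Ext}
Let $F$ be a field of characteristic zero containing a primitive $p$-th root of unity. Let $A$ be a central simple $F$-algebra of exponent dividing $p$ and index dividing $n$. Then there is a field extension $L/F$ with the following properties.
\begin{enumerate}
\item The degree $[L:F]$ is prime to $p$ and is at most $b(n)/n$.
\item The algebra $A_L$ is Brauer equivalent to a tensor product of at most $n/(p-1)$ symbol algebras of degree $p$.
\end{enumerate}
\end{thm}

The field $L$ is the residue field of an isolated point of a degeneracy locus of semi-invariant forms. That some such point has degree prime to $p$ is a statement about Chern numbers over $\C$, and it involves neither $F$ nor $A$. In particular, we use neither the $K$-cohomology of Severi--Brauer varieties nor Hilbert's Theorem 90 for $K_2$. The generation of the $p$-torsion of $\Br(F)$ by symbols is a consequence of the argument.

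\subsection{Applications}
Our first application concerns higher exponents. Define a sequence of powers of $p$ by
\[
n_1=n,\qquad n_{s}=n\,p^{\,s(n_1+\cdots+n_{s-1})}\quad (s\ge2).
\]

\begin{thm}\label{thm:Higher}
Let $F$ be a field containing a primitive $p^s$-th root of unity. Then every central simple $F$-algebra of exponent dividing $p^s$ and index dividing $n$ is Brauer equivalent to a tensor product of at most $b(n_1)\cdots b(n_s)$ symbol algebras of degree $p^s$.
\end{thm}

Amitsur asked whether every central simple algebra has a metabelian splitting field. This was answered by \cite{MS} (see \cite[\S~2]{ABGV}). The second application bounds the degree of such a field.

\begin{cor}\label{cor:Split}
Let $F$ be any field of characteristic different from $p$. Then every central simple $F$-algebra of exponent $p$ and index $n$ is split by a Galois extension with metabelian group of order at most $(p-1)p^{(p-1)b(n)}$. For $p=2$, this extension can be chosen multiquadratic.
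\end{cor}

\begin{remk}
We do not expect these bounds to be close to optimal. For the fields to which it applies, the bound of \cite{Matzri-2} is much smaller than ours.
\end{remk}

\subsection{Brief outline of this paper}
Let $V_N$ be the Schr\"odinger representation of the Heisenberg group of order $p^{2N+1}$, and let $E_N=(\Z/p)^{2N}$. Presentations of $A$ by $N$ symbols arise from points on a twisted form of $\P(V_N\otimes\C^n)/E_N$. After some preliminaries in \S~\ref{sec:Morava}, we collect the relevant Chern numbers of this projective space into an ideal $J_N$ in the Morava $K$-theory of $BE_N$. We show in \S~\ref{sec:Heis} that $J_N\neq0$ for large $N$.

In \S~\ref{sec:First}, we take the least such $N$ and show that $J_N$ is killed by the $np^N$-th power of the maximal ideal. In \S~\ref{sec:Number}, we show that the annihilator of $J_N$ is stable under divided difference operators. The two facts together force $N\le n/(p-1)$. For $N$ this small, a non-zero element of $J_N$ yields an ordinary Chern number prime to $p$, and Theorem~\ref{thm:Ext} follows in \S~\ref{sec:Degree}. The remaining results are proven in \S~\ref{sec:Appl}.

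Several of the ideas have appeared in other contexts. Chern numbers were used to produce points of degree prime to $p$ in Rost's work on the chain lemma (see \cite{HW}). The comparison of Morava $K$-theory of large height with Chow groups modulo $p$ is a theme of Vishik's work \cite{Vishik}. Integration over orbifolds in Morava $K$-theory was used by Abouzaid and Blumberg \cite{AB}. Counting only those zeros of an equivariant section which have trivial stabilizer is an idea of Fukaya and Ono, developed in \cite{BX}. The invariant theory in \S~\ref{sec:Number} rests on a theorem of Kac and Peterson \cite{KP}.

\section{Equivariant Morava $K$-theory and Null Varieties}\label{sec:Morava}
\subsection{Basic Notations}
We fix $p$ and $n=p^r$ with $r\ge1$, and we set $G=\GL_n/\mu_p$. We also fix an integer $h$ such that
\begin{equation}\label{eqn:h}
p^h>np^n.
\end{equation}
All varieties are over $\C$ until \S~\ref{sect:Twist}, and $\P(-)$ denotes the space of lines.

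We write $K^*(-)$ for the Morava $K$-theory $K(h)^*(-)$ at $p$, with $v_h$ set equal to $1$. It is graded by $\Z/2(p^h-1)$, its coefficient ring is $\F_p$, and its formal group law $+_K$ has $p$-series $[p](x)=x^{p^h}$. If a group $\Gamma$ acts on $Y$, then $Y_{h\Gamma}$ denotes the Borel construction and $K^*_\Gamma(Y)=K^*(Y_{h\Gamma})$.

The complex orientation provides Chern classes, and Gysin maps for equivariant morphisms of smooth projective varieties. The Gysin map to a point is always denoted by $\pi_*$. Classes coming from complex cobordism are central, so the non-commutativity of $K(h)$ for $p=2$ will play no role.

\subsection{Chern classes and Gysin maps}
We shall use the following standard facts. Here $\Gamma$ is a finite group acting on a smooth projective variety $Y$, and all bundles and subvarieties are equivariant.

\begin{enumerate}
\item[(K1)] The ring $K^*_\Gamma(Y)$ is finite-dimensional \cite{Ravenel}. Hence the Chern classes $c_i$ with $i>0$ are nilpotent, and power series in them are polynomials.

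\item[(K2)] Let $E$ be an elementary abelian $p$-group, and let $x_1,\dots,x_m$ be the first Chern classes of a basis of its characters. Then
\[
K^*(BE)=\F_p[x_1,\dots,x_m]/(x_1^{p^h},\dots,x_m^{p^h}).
\]
The transfer of $1$ from the trivial subgroup is $\sigma=\prod_i [p](x_i)/x_i=\prod_i x_i^{p^h-1}$ (see \cite{Quillen-2}). It has degree zero and lies in every non-zero ideal.

\item[(K3)] Let $\sF$ be a bundle of rank $k\geq 1$ on $Y$, and let $\xi=c_1(\sO(1))$ on $\P(\sF)$. The push-forward of $\xi^j$ to $Y$ is a polynomial in the Chern classes of $\sF$. Its constant term is $1$ if $j=k-1$ \cite{Quillen-1}.

\item[(K4)] Let $j:D\to Y$ be a smooth divisor and let $\eta$ be a virtual bundle on $D$. For $i>0$, the class $c_i(j_*\eta)$ is the push-forward of a polynomial in the Chern classes of $\eta$ and of the normal bundle. This is the Riemann--Roch theorem without denominators. It is clear when $\eta$ extends to $Y$, and the general case follows by deformation to the normal cone as in \cite[\S~15.3]{Fulton}.

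\item[(K5)] Let $\beta:Y'\to Y$ be the blow-up along a smooth subvariety $i:Z\to Y$. Then $\beta_*(1)=1+i_*(z)$, where $z$ is a polynomial in the Chern classes of the normal bundle (see \cite[\S~2.5]{LM} and (K3)).
\end{enumerate}

\subsection{Null varieties}
Let $E$ be an elementary abelian $p$-group. By an \emph{$E$-variety}, we mean a smooth projective variety, possibly disconnected, with an action of $G\times E$.

\begin{defn}
For an $E$-variety $Y$, let $\sT(Y)\subset K^*_E(Y)$ be the subring generated by the Chern classes of all $(G\times E)$-equivariant algebraic vector bundles and the idempotents of the invariant open and closed subsets. We set
\[
J(Y)=\pi_*\sT(Y)\subset K^*(BE),\qquad
\sN(Y)=\{t\in\sT(Y)\mid \pi_*(t\,\sT(Y))=0\}.
\]
These are homogeneous ideals of $K^*(BE)$ and $\sT(Y)$, respectively. We say that $Y$ is \emph{null} if $J(Y)=0$.
\end{defn}

The Chern classes here are only $E$-equivariant. The group $G$ serves to select the bundles which survive twisting by an algebra of exponent $p$.

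\begin{lem}\label{lem:Null}
Let $Y$ be an $E$-variety.
\begin{enumerate}
\item If $Y=E\times^{E'}Y_1$ for a subgroup $E'$ and a null $E'$-variety $Y_1$, then $Y$ is null.
\item If $\sF$ is a $(G\times E)$-equivariant bundle of positive rank, then $J(\P(\sF))=J(Y)$.
\item Let $D_1,\dots,D_m\subset Y$ be smooth invariant divisors which are null. If two classes $a,a'\in K_0^{G\times E}(Y)$ agree on $Y\setminus\bigcup D_l$, then $c_i(a)\equiv c_i(a')$ modulo $\sN(Y)$ for all $i$.
\item Let $\beta:Y'\to Y$ be the blow-up along a smooth invariant null subvariety. Then $\pi_*\beta^*t=\pi_*t$ for all $t\in\sT(Y)$, and $J(Y')=J(Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), we have $\sT(Y)=\sT(Y_1)$, and $J(Y)$ is the transfer of $J(Y_1)$.

In (2), the projective bundle formula in equivariant $K$-theory \cite{Thomason} shows that $\sT(\P(\sF))$ is generated by $\xi$ over $\sT(Y)$. By (K3), its push-forward to $Y$ is an ideal of $\sT(Y)$ which contains a unit.

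In (3), localization and d\'evissage \cite{Thomason} give $a-a'=\sum_l j_{l*}\eta_l$ with $\eta_l\in K_0^{G\times E}(D_l)$. By (K4), the class $c_i(j_{l*}\eta_l)\in\sT(Y)$ lies in $j_{l*}\sT(D_l)$ for $i>0$. It therefore lies in $\sN(Y)$ by the projection formula. Now apply the Whitney formula.

The first assertion of (4) follows from (K5) and the projection formula. The exceptional divisor is null by (2). Outside this divisor, every class in $K_0^{G\times E}(Y')$ agrees with a class pulled back from $Y$. Hence $\sT(Y')=\beta^*\sT(Y)+\sN(Y')$ by (3), and this gives the second assertion.
\end{proof}

\section{Heisenberg Groups and the Ideals $J_N$}\label{sec:Heis}
\subsection{The varieties $P_N$}\label{sect:PN}
Fix a primitive $p$-th root of unity $\zeta\in\C$. Let $X$ and $Z$ act on $\C^p$ by $Xe_j=e_{j+1}$ and $Ze_j=\zeta^je_j$ for $j\in\Z/p$. For $N\ge0$, let $V_N=(\C^p)^{\otimes N}$, and let $X_i,Z_i$ be these operators on the $i$-th factor. Together with $\mu_p$, they generate a group $\Gamma_N$ of order $p^{2N+1}$ which acts irreducibly on $V_N$. The quotient $E_N=\Gamma_N/\mu_p$ is an $\F_p$-vector space. The commutator defines a symplectic form $\omega$ on it, which we normalize by $\omega(Z_i,X_i)=1$. We set
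\[
W_N=V_N\otimes\C^n,\qquad P_N=\P(W_N),\qquad J_N=J(P_N)\subset K^*(BE_N).
\]

The group $\GL_n\times\Gamma_N$ acts on $\sO(1)$. Its subgroup $\mu_p\times\mu_p$ acts trivially on $\sO(p)$ and on $W_N(1)=W_N\otimes\sO(1)$. These two bundles are therefore $(G\times E_N)$-equivariant.

Any symplectic basis of $E_N$ lifts, after rescaling, to operators which satisfy the same relations as the $X_i,Z_i$. These relations define a matrix algebra. By the Skolem--Noether theorem, every element of $\Sp(E_N)$ is thus induced by conjugation in $\PGL(V_N)$. It follows that $J_N$ is stable under $\Sp(E_N)$.

\begin{lem}\label{lem:Gen}
The ring $\sT(P_N)$ is generated by the Chern classes of the characters of $E_N$, of $\sO(p)$ and of $W_N(1)$.
\end{lem}
\begin{proof}
By the projective bundle formula, $K_0^{G\times E_N}(P_N)$ is spanned by the bundles $U\otimes U'\otimes\sO(j)$. Here $U$ and $U'$ are irreducible representations of $\Gamma_N$ and $\GL_n$ on which $z\in\mu_p$ acts by $z^j$. After twisting by a power of $\sO(p)$, we can assume $0\le j<p$.

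If $j=0$, then $U$ is a character of $E_N$ and we are done. Suppose $j\neq0$. The character of $U$ is then supported on $\mu_p$, and $[U]$ is the Adams operation $\psi^j[V_N]$. A cyclic permutation of order $n$ generates a group which acts freely on the weights of $U'$, because the sum of the coordinates of each weight is prime to $p$. Hence $n$ divides $\dim U'$. In $K_0^{E_N}(P_N)$, our bundle is thus a multiple of $\psi^j[W_N(1)]$. Its Chern classes are polynomials in those of $W_N(1)$.
\end{proof}

\subsection{Non-vanishing for large $N$}
We need two results from homotopy theory. Let $\mathbf S$ denote the Eilenberg--Mac Lane space $K(\Z/p,2)$.

The first result is due to Ravenel and Wilson \cite{RW} (see \cite[Appendix]{JW} for $p=2$). It says that the Pontryagin algebra $K_*(\mathbf S)$ is finite-dimensional, and is generated by the image of the cup product map $B\Z/p\times B\Z/p\to\mathbf S$.

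The second is the ambidexterity theorem of Hopkins and Lurie \cite{HL} (see also \cite{CSY}). Let $f:M'\to M$ be a map of spaces whose homotopy fibers are $\pi$-finite. The theorem provides a natural transformation $f_*f^*\to\mathrm{id}$ on local systems of $K(h)$-local spectra over $M$, which is compatible with composition and base change. Applied to the constant system, it gives a transfer
\[
f_!:K^*(M')\to K^*(M).
\]

By naturality in the local system, $f_!$ satisfies the projection formula. It also commutes with the Gysin map of a bundle of compact complex manifolds over $M$ and that of its pull-back to $M'$. Indeed, such a Gysin map is induced by a map of local systems, from the fiberwise cochains to a shift of the constant system.

\begin{prop}\label{prop:Nonzero}
The ideal $J_N$ is non-zero for all large $N$.
\end{prop}
\begin{proof}
We drop the index $N$ and consider the homotopy Cartesian square
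\[
\begin{array}{ccc}
P_{h\Gamma}&\xrightarrow{\ q\ }&P_{hE}\\
\downarrow&&\downarrow\\
B\Gamma&\xrightarrow{\ f\ }&BE.
\end{array}
\]

We first show that $f_!(1)\in J$. Let $\xi=c_1(\sO(1))\in K^*_\Gamma(P)$. By (K3), the class $u=\pi_*(\xi^{\dim P})$ is a unit, and $u^{-1}$ is a polynomial in the Chern classes of $W$. Since $W=W(1)\otimes\sO(-1)$ on $P$, we can write
\[
a:=u^{-1}\xi^{\dim P}=\sum_j q^*(t_j)\,\xi^j\qquad\text{with } t_j\in\sT(P).
\]
As $\pi_*a=1$, we get
\[
f_!(1)=f_!\pi_*(a)=\pi_*q_!(a)=\sum_j\pi_*\bigl(t_j\,q_!(\xi^j)\bigr).
\]

The group $\mu_p$ acts faithfully on the fibers of $\sO(1)$. Hence $q$ is the base change of the $p$-th power map $\C\P^\infty\to\C\P^\infty$ along the classifying map of $\sO(p)$. It follows that $q_!(\xi^j)$ is a power series in $c_1(\sO(p))$. It therefore lies in $\sT(P)$, and $f_!(1)\in J$.

Next, $B\Gamma$ is the homotopy fiber of the map $\alpha:BE\to\mathbf S$ which classifies the central extension. So $f_!(1)=\alpha^*\iota_!(1)$, where $\iota:\mathrm{pt}\to\mathbf S$ is the base point. The class $\iota_!(1)$ is non-zero, because its transfer along $\mathbf S\to\mathrm{pt}$ is $1$.

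Up to sign, $\alpha$ is the sum of $N$ cup product maps. The image of $\alpha_*$ is thus spanned by the products of at most $N$ of the Ravenel--Wilson generators. For large $N$, this is all of $K_*(\mathbf S)$. Then $\alpha^*$ is injective and $f_!(1)\ne0$.
\end{proof}

\section{The First Non-zero Ideal}\label{sec:First}
From now on, $N\ge0$ denotes the \emph{least} integer such that $J_N\neq0$. We write $\Gamma,E,V,W,P,J$ for the objects with index $N$, and we set
\[
d=\dim P=np^N-1,\qquad R=K^*(BE).
\]
Let $\fm$ be the maximal ideal of $R$. In this section, we show that the points of $P$ with non-trivial stabilizer do not contribute to $J$.

\subsection{Wonderful models}
Let $E'\subset E$ be a subgroup with preimage $\Gamma'\subset\Gamma$. An \emph{arrangement} for $E'$ is a pair $(U,\mathcal A)$ of the following kind. The space $U$ is a non-zero representation of $\Gamma'$ on which $\mu_p$ acts by scalar multiplication. The set $\mathcal A$ is a finite $\Gamma'$-stable set of non-zero proper subspaces of $U$ which is closed under non-zero intersections.

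Let $Y(U)$ be obtained from $\P(U\otimes\C^n)$ by blowing up the strict transforms of the subspaces $\P(U'\otimes\C^n)$, for $U'\in\mathcal A$, in order of increasing dimension. This is the maximal wonderful model of De Concini and Procesi \cite{DP}. We recall its properties. Members of $\mathcal A$ and their quotients carry the arrangements formed by the members lying in between.
\begin{enumerate}
\item[(W1)] Each center is a disjoint union of models $Y(U')$ with $U'\in\mathcal A$.
\item[(W2)] The exceptional divisors $D_{U'}$ have simple normal crossings. A set of them has non-empty intersection only if it corresponds to a chain $U_1\subset\cdots\subset U_k$. The intersection is then canonically $Y(U_1)\times Y(U_2/U_1)\times\cdots\times Y(U/U_k)$.
\item[(W3)] The ideal of $\P(U'\otimes\C^n)$ pulls back to the ideal of $\sum_{U''\subset U'}D_{U''}$.
\end{enumerate}

\begin{lem}\label{lem:Wonderful}
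Let $E'\subsetneq E$, and let $U_1,\dots,U_k$ be arrangements for $E'$ with $k\ge1$. Then $Y(U_1)\times\cdots\times Y(U_k)$ is a null $E'$-variety.
\end{lem}
\begin{proof}
Write $E'=E^{\rm rad}\times E''$, where $E^{\rm rad}$ is the radical of $\omega|_{E'}$. Then $E''$ is symplectic of dimension $2N'$ with $N'<N$.

Let $U_0\subset U_1$ be an irreducible subrepresentation, and put $Q=\P(U_0\otimes\C^n)$. The group $E^{\rm rad}$ acts trivially on $Q$. As in \S~\ref{sect:PN}, a symplectic basis of $E''$ identifies $(E'',Q)$ with $(E_{N'},P_{N'})$. Decomposing equivariant bundles into $E^{\rm rad}$-eigenbundles, we get
\[
J(Q)=K^*(BE^{\rm rad})\otimes J_{N'}=0.
\]

Let $Q'=\prod_i\P(U_i\otimes\C^n)$. The bundle $U_i\otimes\C^n\otimes\sO(1)$ on $\P(U_j\otimes\C^n)$ is $(G\times E')$-equivariant for all $i,j\ge0$. Hence $Q\times Q'$ is an iterated projective bundle over each of $Q$ and $Q'$. Lemma~\ref{lem:Null}(2) shows that $Q'$ is null.

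We now argue by induction on the dimension, for all proper subgroups at once. The product of the $Y(U_i)$ is obtained from $Q'$ by a sequence of blow-ups. By (W1), each orbit of components of a center is induced from a product of the same kind, of smaller dimension, for a subgroup of $E'$. (A projective space is the model of an empty arrangement.) The centers are thus null by induction and Lemma~\ref{lem:Null}(1). We conclude by Lemma~\ref{lem:Null}(4).
\end{proof}

\subsection{Bundles generated by invariant sections}
Let $\rho:P\to P/E$ be the quotient map, and let $P^\circ\subset P$ be the open set on which $E$ acts freely. For a $(G\times E)$-equivariant bundle $\sF$ on $P$, let $\sF^\flat\subset\sF$ be the image of $\rho^*((\rho_*\sF)^E)$. This is an equivariant subsheaf which equals $\sF$ over $P^\circ$.

\begin{prop}\label{prop:Resolve}
There are an $E$-variety $Y$ and an equivariant birational morphism $\beta:Y\to P$ with the following properties.
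\begin{enumerate}
\item For every $(G\times E)$-equivariant bundle $\sF$ on $P$, the image $\wt\sF$ of $\beta^*\sF^\flat$ in $\beta^*\sF$ is locally free.
\item For all such bundles $\sF_a$, all integers $i_a>0$ and all $t\in\sT(P)$, one has
\[
\pi_*\Bigl(t\prod_a c_{i_a}(\sF_a)\Bigr)=\pi_*\Bigl(\beta^*t\,\prod_a c_{i_a}(\wt\sF_a)\Bigr).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Consider the subspaces of $V$ which are sums of weight spaces of some abelian subgroup of $\Gamma$. Let $\mathcal A$ consist of those intersections of such subspaces which are non-zero and proper. Then $(V,\mathcal A)$ is an arrangement for $E$.

We first describe $\sF^\flat$ near a point $w\in P$ with stabilizer $C\subset E$. The preimage of $C$ in $\Gamma$ has an eigenvector in $W$, so it is abelian. We can therefore choose affine coordinates centered at $w$ which are eigenvectors for $C$. Let $\nu$ be a non-trivial character of $C$ which occurs among them. The coordinates of weight $\nu$ generate the ideal $I_\nu$ of a subspace $\P(V'\otimes\C^n)$. Here $V'\in\mathcal A$ is the sum of all the weight spaces in $V$ but one.

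The completion of $(\rho_*\sF)^E$ at $\rho(w)$ is the module of $C$-invariants in the completion of $\sF_w$. Hence $\sF^\flat_w$ is generated by the $C$-invariant germs. If we choose a basis of $\sF_w$ consisting of eigenvectors, then $\sF^\flat_w$ becomes a direct sum of non-zero ideals $\sI_\kappa$. The ideal $\sI_\kappa$ is generated by the monomials of a given weight $\kappa$. It is thus a sum of products of the ideals $I_\nu$. As $w$ and $\sF$ vary, only finitely many such expressions occur.

We now construct $Y$, starting from $Y(V)$. Since $V$ is irreducible, every member of $\mathcal A$ has a proper stabilizer in $E$. By (W1) and Lemmas~\ref{lem:Wonderful} and~\ref{lem:Null}(1), the centers of $Y(V)\to P$ are null. Let $D_j$ be the disjoint union of the divisors $D_{V'}$ with $\dim V'=j$. The $D_j$ are smooth and invariant, and they have normal crossings. We call the intersections of one or more of them the \emph{strata}. By (W2) and the same two lemmas, all strata are null.

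By (W3), the pull-back of each $\sI_\kappa$ agrees locally with one of finitely many ideals generated by monomials in the $D_j$. A monomial ideal can be made invertible by repeatedly blowing up intersections of two boundary divisors \cite{Goward}. This procedure can be carried out on an affine space with its coordinate hyperplanes and then pulled back. It therefore applies to the disconnected divisors $D_j$, and it is equivariant. Let $Y\to Y(V)$ be such a sequence for all of our finitely many ideals. Then (1) holds.

At each step of this sequence, the center is a stratum. Each new stratum is either a projective bundle over an old stratum or the blow-up of an old stratum along another one. By Lemma~\ref{lem:Null}, all centers and all strata remain null. Hence $\pi_*\beta^*=\pi_*$ on $\sT(P)$.

Finally, a point with non-trivial stabilizer lies in $\P(V'\otimes\C^n)$ for some $V'\in\mathcal A$. So $\wt\sF=\beta^*\sF$ outside the boundary divisors of $Y$. Lemma~\ref{lem:Null}(3) now gives (2).
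\end{proof}

Let $e=|\Gamma|=p^{2N+1}$ and $H=\sO(p)^{\otimes e/p}=\sO(e)$. Let $\sE$ be the following finite set of $(G\times E)$-equivariant bundles on $P$:
\begin{equation}\label{eqn:List}
\chi\otimes H^d\quad(\chi\text{ a character of }E),\qquad \sO(p)\otimes H^d,\qquad W(1)\otimes H^d.
\end{equation}
For $\sF\in\sE$, we set $M(\sF)=H^0(P,\sF)^E$. This is a representation of $G$.

\begin{lem}\label{lem:Descend}
For $\sF\in\sE$, the $E$-equivariant bundle $\wt\sF$ is the pull-back of a bundle $\ov\sF$ on $Y/E$ which is generated by $M(\sF)$.
\end{lem}
\begin{proof}
The bundle $H$ is generated by the invariant sections $\prod_{\gamma\in\Gamma}\gamma\phi$ with $\phi\in W^*$. It therefore descends to an ample and globally generated line bundle $\ov H$ on $P/E$.

For $0<i\le d$, the bundle $\sF\otimes H^{-i}$ is a sum of line bundles of non-negative degree. Hence
\[
H^i\bigl(P/E,(\rho_*\sF)^E\otimes\ov H^{-i}\bigr)=H^i(P,\sF\otimes H^{-i})^E=0
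\]
for all $i>0$. By Mumford's regularity theorem \cite[Theorem~1.8.5]{Laz}, the sheaf $(\rho_*\sF)^E$ is globally generated. So $M(\sF)$ generates $\sF^\flat$, and hence also $\wt\sF$. The resulting morphism from $Y$ to a Grassmannian is $E$-invariant, so it factors through $Y/E$.
\end{proof}

By a \emph{Chern monomial of degree $k$}, we mean an expression $m=\prod_a c_{i_a}(\sF_a)$ with $\sF_a\in\sE$, $1\le i_a\le\operatorname{rk}\sF_a$ and $\sum_a i_a=k$. Since $H^d\in\sE$, Lemma~\ref{lem:Gen} shows that the Chern monomials span $\sT(P)$ over $\F_p$. If $k=d$, we define the ordinary Chern number
\[
c(m)=\int_{Y/E}\prod_a c_{i_a}(\ov\sF_a)\ \in\Z.
\]

\begin{cor}\label{cor:Dim}
Let $m$ be a Chern monomial of degree $k$.
\begin{enumerate}
\item If $k>d$, then $\pi_*(tm)=0$ for all $t\in\sT(P)$.
\item If $k=d$, then $\pi_*(m)=c(m)\,\sigma$.
\end{enumerate}
Moreover, $\fm^{d+1}J=0$.
\end{cor}
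\begin{proof}
By Proposition~\ref{prop:Resolve}, we can replace $m$ with the image in $K^*_E(Y)$ of the class
\[
\prod_a c_{i_a}(\ov\sF_a)\in MU^{2k}(Y/E).
\]
The space $Y/E$ is an irreducible projective variety of dimension $d$. So this group vanishes for $k>d$, which proves (1).

For $k=d$, the group is $H^{2d}(Y/E,\Z)=\Z$. It is generated by the class of a smooth point over which $E$ acts freely. This class pulls back to the class of a free orbit in $Y$, whose push-forward is $\sigma$ by (K2). This proves (2).

The class $c_1(\chi)$ is a polynomial without constant term in $c_1(\chi\otimes H^d)$ and $c_1(H^d)$. A product of $d+1$ such classes is thus a combination of Chern monomials of degree greater than $d$. The last assertion now follows from (1).
\end{proof}

\section{Proof of Theorem~\ref{thm:Ext}: the number of symbols}\label{sec:Number}
Our aim in this section is to prove that $N\le n/(p-1)$. We can assume $N\ge1$.

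\subsection{Generalized invariants of the symplectic group}
Let $S=\Sym(E^*)$. This is a polynomial ring over $\F_p$ in $2N$ variables of degree one. For $0\ne v\in E$, let $\ell_v=\omega(v,-)$ and define
\[
(s_vg)(z)=g(z+\ell_v(z)v),\qquad \Delta_vg=(s_vg-g)/\ell_v\qquad(g\in S).
\]
These operators satisfy $\Delta_v(gg')=\Delta_v(g)\,g'+s_v(g)\,\Delta_v(g')$.

We call an ideal of $S$ \emph{stable} if it is preserved by all $\Delta_v$. Such an ideal is also preserved by all $s_v$. Let $I$ be the sum of all proper homogeneous stable ideals. If $g$ is homogeneous of positive degree and all $\Delta_vg$ lie in $I$, then $I+(g)$ is stable, and so $g\in I$. In particular, $I$ contains the $\Sp(E)$-invariants of positive degree, and $S/I$ is finite-dimensional.

The next lemma is a special case of a theorem of Kac and Peterson \cite{KP}. We include the short proof.

\begin{lem}\label{lem:KP}
The ideal $I$ is generated by a homogeneous regular sequence of length $2N$.
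\end{lem}
\begin{proof}
Let $f_1,\dots,f_k$ be minimal homogeneous generators of $I$. An ideal $I$ in a regular local ring is generated by a regular sequence if $I/I^2$ is free over the quotient ring \cite{Vas}. So it suffices to show that in every homogeneous relation $\sum a_jf_j\in I^2$, all $a_j$ lie in $I$.

Suppose not, and choose a counterexample of least degree. Among the indices with $a_i\notin I$, choose $i$ such that $\deg f_i$ is maximal. The minimality of the generators implies $\deg a_i>0$. Hence $\Delta_va_i\notin I$ for some $v$.

Write $\Delta_vf_j=\sum_l c_{jl}f_l$, where $c_{jl}=0$ unless $\deg f_l<\deg f_j$. Since $I^2$ is stable, applying $\Delta_v$ gives a relation of smaller degree. The coefficient of $f_i$ in it is
\[
\Delta_va_i+\sum_{\deg f_j>\deg f_i}s_v(a_j)\,c_{ji}.
\]
This does not lie in $I$, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:Growth}
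If a proper homogeneous stable ideal contains all forms of degree $k+1$, then
\[
k\ge N\bigl((p-1)p^N-1\bigr).
\]
\end{prop}
\begin{proof}
Let $\fq\subset S$ be the intersection of the kernels of the maps $S\to\Sym(\Lambda^*)$, where $\Lambda$ runs through the Lagrangian subspaces of $E$. This ideal has height $N$ and is preserved by $\Sp(E)$.

Let $g\in I\setminus\fq$ be homogeneous of least degree. Then all $\Delta_vg$ lie in $\fq$. Since the transvections generate $\Sp(E)$, the class of $g$ in $S/\fq$ is invariant. Choose $\Lambda$ with $g|_\Lambda\neq0$. The stabilizer of $\Lambda$ surjects onto $\GL(\Lambda)$, so $g|_\Lambda$ is $\GL(\Lambda)$-invariant.

For $v\in\Lambda$, we have $\ell_v|_\Lambda=0$. Hence $(\Delta_vg)|_\Lambda$ is the derivative of $g|_\Lambda$ in the direction $v$. All these derivatives vanish, so $g|_\Lambda$ is the $p$-th power of an invariant of positive degree. By Dickson's theorem \cite{Dickson}, such an invariant has degree at least $p^N-p^{N-1}$. We conclude that $\deg g\ge(p-1)p^N$.

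Now let $f_1,\dots,f_{2N}$ be as in Lemma~\ref{lem:KP}. At most $N$ of them lie in $\fq$. So at least $N$ of them have degree at least $(p-1)p^N$. The top degree of $S/I$ is $\sum_j(\deg f_j-1)$, and it is at most $k$ by hypothesis.
\end{proof}

\subsection{The annihilator of $J$}
The first Chern class identifies $E^*$ with $\fm/\fm^2$. Let $\fa$ be the kernel of the resulting surjection
\[
S\to\mathrm{gr}_\fm(R/\Ann J).
\]
This is a homogeneous ideal which is preserved by $\Sp(E)$. It is proper because $J\ne0$.

\begin{prop}\label{prop:Stable}
The ideal $\fa$ is stable.
\end{prop}
\begin{proof}
The group $\Sp(E)$ is transitive on the non-zero vectors, so it suffices to consider $v=Z_1$. We take as generators of $R$ the first Chern classes of the characters dual to the basis $X_i,Z_i$. Let $x$ and $y$ correspond to $X_1$ and $Z_1$.

Let $T\subset\PGL_p$ be the diagonal torus, acting on the first factor of $V=\C^p\otimes V_{N-1}$. Put
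\[
B=(T\rtimes\langle X_1\rangle)\times E_{N-1},\qquad B_0=T\times E_{N-1}.
\]
Then $E\subset B$, and $x$ comes from a character of $B$ with kernel $B_0$.

The bundles $W(1)$ and $\sO(p)\otimes\det(\C^p)$ are $B$-equivariant, because the scalars of $\GL_p$ act trivially on them. As an $E$-bundle, the second one differs from $\sO(p)$ by a character. By Lemma~\ref{lem:Gen}, the ideal $J$ is generated by the restrictions to $E$ of the classes
\[
\theta=\pi_*(t)\in K^*(BB),
\]
where $t$ is a product of $B$-equivariant Chern classes of these two bundles.

\smallskip
\emph{Step 1: the class $\theta$ vanishes on $B_0$.}
The ring $K^*(BB_0)$ is a power series ring over $K^*(BE_{N-1})$. The first Chern class of a root of $\PGL_p$ can be taken as one of the variables, so it is not a zero divisor. We can therefore invert these classes.

The stabilizer in $B_0$ of a point outside $P^T$ lies in the kernel of $\alpha^p$ for some root $\alpha$, and $c_1(\alpha^p)=c_1(\alpha)^{p^h}$. The localization theorem \cite[Chap.~III, \S~3]{tD} thus gives
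\[
\theta|_{B_0}=\sum_Q\pi_*\bigl(t|_Q\cdot c_{\rm top}(N_{Q/P})^{-1}\bigr),
\]
where $Q$ runs through the $p$ components of $P^T$.

Each $Q$ is a copy of $P_{N-1}$. The restrictions of our two bundles to $Q$ are sums of twists of $W_{N-1}(1)$ and $\sO(p)$ by characters of $T$. The normal bundle is a sum of twists of $W_{N-1}(1)$ by roots. Hence every summand lies in the ideal generated by $J_{N-1}=0$.

\smallskip
\emph{Step 2: the class $\theta$ is divisible by $x$ in $K^*(BB)$.}
The circle bundle over $BB$ with Euler class $x$ is the mapping torus of a self-equivalence of $BB_0$. The ring $K^*(BB_0)$ is concentrated in even degrees. By the Wang sequence, the even part of the cohomology of the mapping torus injects into $K^*(BB_0)$. Step 1 and the Gysin sequence now give $\theta=x\theta'$ with $\theta'\in K^*(BB)$.

\smallskip
\emph{Step 3: conclusion.}
There is an element of $T$ which conjugates $X_1$ to $X_1Z_1$ in $\PGL_p$. It normalizes $E$. The induced automorphism $s$ of $R$ sends $y$ to $y+_Kx$ and fixes the other generators. Inner automorphisms act trivially on $K^*(BB)$, so $s$ fixes the restriction of $\theta'$. We denote the restrictions of $\theta$ and $\theta'$ to $E$ by the same letters.

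Let $\widehat S$ be the power series ring on our generators of $R$. We lift $s$ to $\widehat S$ by the same formula and put $\widehat\Delta=(s-1)/x$. Suppose that $g\in\widehat S$ annihilates $J$. Then $xg\theta'=0$ in $R$, so $g\theta'\in x^{p^h-1}R$. Applying $s-1$, we get
\[
\widehat\Delta(g)\,\theta=(sg-g)\,\theta'\in x^{p^h-1}(s-1)R\subset x^{p^h}R=0.
\]
Hence $\widehat\Delta(g)$ annihilates $J$ too.

The non-zero homogeneous elements of $\fa$ are the initial forms of the series $g$ which annihilate $J$. If $g$ has initial form $g_k$ of degree $k$, then $\widehat\Delta g$ equals $\Delta_vg_k$ up to terms of degree at least $k$. It follows that $\Delta_vg_k\in\fa$.
\end{proof}

\begin{cor}\label{cor:N}
One has $N\le n/(p-1)$.
\end{cor}
\begin{proof}
By Corollary~\ref{cor:Dim}, the ideal $\fa$ contains all forms of degree $d+1$. Propositions~\ref{prop:Growth} and~\ref{prop:Stable} give
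\[
N(p-1)p^N-N\le np^N-1.
\]
Since $N<p^N$, this is impossible if $N(p-1)\ge n+1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Ext}: the degree of the extension}\label{sec:Degree}
\subsection{A Chern number prime to $p$}
Corollary~\ref{cor:N} and \eqref{eqn:h} show that $d<p^h-1$. This allows us to pass from Morava $K$-theory to a count of points.

\begin{prop}\label{prop:Number}
There is a Chern monomial $m$ of degree $d$ such that $c(m)$ is prime to $p$.
\end{prop}
\begin{proof}
Since $J\neq0$, we have $\sigma\in J$. So $\sigma$ is a linear combination of classes $\pi_*(m)$ with $m$ a Chern monomial. If $m$ has degree $k$, then $\pi_*(m)$ is homogeneous of degree $2(k-d)$ in $\Z/2(p^h-1)$. This degree is non-zero for $k<d$, whereas $\sigma$ has degree zero. For $k>d$, the class $\pi_*(m)$ vanishes. Hence $\pi_*(m)=c(m)\sigma$ is non-zero for some $m$ of degree $d$.
\end{proof}

Fix such a monomial $m=\prod_a c_{i_a}(\sF_a)$ and put $c=c(m)$. Let
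\[
M=\bigoplus_a M(\sF_a)^{\oplus(\operatorname{rk}\sF_a-i_a+1)}.
\]
A point of $M$ gives a tuple of $\operatorname{rk}\sF_a-i_a+1$ invariant sections of $\sF_a$ for each $a$. Let
\[
\Sigma\subset M\times P^\circ/E
\]
be the closed subscheme on which each of these tuples is linearly dependent. It is $G$-invariant.

\begin{lem}\label{lem:Count}
Over a dense open subset of $M$, the projection $\Sigma\to M$ is finite \'etale of degree $c$. Moreover, $nc\le b(n)$.
\end{lem}
\begin{proof}
The bundles $\ov\sF_a$ on $Y/E$ are generated by $M(\sF_a)$. By Kleiman's transversality theorem \cite{Kleiman}, the degeneracy loci of general tuples of sections meet in $c$ reduced points (see \cite[\S~14.4]{Fulton}). These points avoid any given proper closed subset of $Y/E$. In particular, we can assume that they lie over the open subset of $P^\circ/E$ above which $\beta$ is an isomorphism. Since $\wt\sF_a=\beta^*\sF_a$ on $\beta^{-1}(P^\circ)$, they form the whole fiber of $\Sigma$. This proves the first assertion.

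The preimages of these $c$ points in $P$ are isolated in the common zero set of the maximal minors of our tuples. By \eqref{eqn:List}, these minors are forms of degree at most
\[
(d+1)(ed+p)\le e(d+1)^2=p^{2r+4N+1}\le p^{6n}.
\]
Here we have used $N\le n$ and $r<n$. The refined B\'ezout theorem \cite[\S~12.3]{Fulton} gives $c\le p^{6nd}$. Hence
\[
nc\le p^{6n(d+1)}\le p^{6n^2p^n}.\qedhere
\]
\end{proof}

\subsection{Twisting by an algebra}\label{sect:Twist}
The groups $G$ and $E$, their actions on $P$, and the bundles in $\sE$ are defined over $\Q(\zeta)$. The same is therefore true of $M$ and $\Sigma$. The first assertion of Lemma~\ref{lem:Count} then holds over every field containing $\Q(\zeta)$.

\begin{proof}[Proof of Theorem~\ref{thm:Ext}]
We can assume that $A$ has degree $n$. The connecting map of the sequence
\[
1\to\G_m/\mu_p\to G\to\PGL_n\to1
\]
sends $A$ to $p[A]=0\in\Br(F)$. Hence $A$ comes from a $G$-torsor $\tau$ over $F$.

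We twist $\Sigma\to M$ by $\tau$. Since $G$ acts linearly on $M$, the twist ${}^\tau M$ is an affine space over the infinite field $F$. By Lemma~\ref{lem:Count}, it has an $F$-point whose fiber in ${}^\tau\Sigma$ is finite \'etale of degree $c$. As $c$ is prime to $p$, some point of this fiber has a residue field $L$ of degree prime to $p$. We have $[L:F]\le c\le b(n)/n$, which is (1).

We have obtained an $L$-point of $({}^\tau P^\circ)/E$. Its fiber in ${}^\tau P^\circ$ is an $E$-torsor $\epsilon$ over $L$ with an equivariant map to ${}^\tau P$. Hence the twist of $P_L$ by $(\tau,\epsilon)$ has an $L$-point.

This twist is the Severi--Brauer variety of $A'\otimes A_L$, where $A'$ is the twist of $\operatorname{End}(V)$ by $\epsilon$. The algebra $A'$ is a tensor product of $N$ twists of $M_p$ by torsors under $\langle X,Z\rangle\subset\PGL_p$. Each of these twists is a symbol algebra of degree $p$. Since $A'\otimes A_L$ is split, $A_L$ is Brauer equivalent to the opposite of $A'$. This is again a product of $N$ symbol algebras. Corollary~\ref{cor:N} now gives (2).
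\end{proof}

\section{Applications to symbol length}\label{sec:Appl}
We shall use the following theorem of Rosset and Tate \cite{RT}. Suppose that $F$ contains a primitive $m$-th root of unity and $L/F$ is a finite separable extension. Then the corestriction of a symbol $(a,b)_m$ over $L$ is a sum of at most $[L:F]$ symbols of degree $m$ in $\Br(F)$ (see also \cite[\S\S~7.4, 7.5]{GS}).

\begin{proof}[Proof of Theorems~\ref{thm:Main} and~\ref{thm:Higher}]
Theorem~\ref{thm:Main} is the case $s=1$ of Theorem~\ref{thm:Higher}. Let $\alpha\in\Br(F)$ have exponent dividing $p^s$ and index dividing $n$.

Assume first that $F$ has characteristic zero. We claim that there is an extension $L/F$ of degree prime to $p$ such that
\[
[L:F]\le\prod_{j=1}^s b(n_j)/n_j
\]
and $\alpha_L$ is a sum of at most $n_1+\cdots+n_s$ symbols of degree $p^s$. For $s=1$, this follows from Theorem~\ref{thm:Ext}.

Let $s\ge2$. The index of $p\alpha$ divides $n$. By induction, there is an extension $L'/F$, subject to the bounds for $s-1$, such that $p\alpha_{L'}=\sum_i(a_i,b_i)_{p^{s-1}}$ with at most $n_1+\cdots+n_{s-1}$ terms. The class
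\[
\alpha'=\alpha_{L'}-\sum_i(a_i,b_i)_{p^s}
\]
is killed by $p$, and its index divides $n_s$. We apply Theorem~\ref{thm:Ext} to $\alpha'$, with $n_s$ in place of $n$. Since $(a,b)_p=(a^{p^{s-1}},b)_{p^s}$ in the Brauer group, the claim follows.

By the Rosset--Tate theorem, $[L:F]\,\alpha$ is a sum of at most
\[
(n_1+\cdots+n_s)[L:F]\le n_1\cdots n_s\,[L:F]\le b(n_1)\cdots b(n_s)
\]
symbols. The integer $[L:F]$ is invertible modulo $p^s$, and a multiple of a symbol is a symbol. So the same bound holds for $\alpha$.

Now suppose that $F$ has positive characteristic, which is necessarily different from $p$. Let $\sO$ be a complete discrete valuation ring with residue field $F$ whose fraction field $F'$ has characteristic zero. By Hensel's lemma, $\sO$ contains the $p^s$-th roots of unity. A representative of $\alpha$ of degree $n$ lifts to an Azumaya algebra over $\sO$ of the same degree and exponent. We apply the previous case to this algebra over $F'$.

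The specialization map $H^2(F',\mu_{p^s}^{\otimes2})\to H^2(F,\mu_{p^s}^{\otimes2})$ attached to a uniformizer takes symbols to symbols \cite[Chap.~7]{GS}. It takes the class of the lift to $\alpha$. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Split}]
By Theorem~\ref{thm:Main}, the algebra becomes equivalent over $F(\mu_p)$ to a product of at most $b(n)$ symbols $(a_i,b_i)_p$. Adjoin to $F(\mu_p)$ the $p$-th roots of all conjugates of the $a_i$ over $F$. The resulting field splits the algebra. It is Galois over $F$, with metabelian group of order at most $(p-1)p^{(p-1)b(n)}$. For $p=2$, it is multiquadratic.
\end{proof}

\end{document}
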